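\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hmargin=1.2in,vmargin=1.2in]{geometry}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\qn}[1]{\langle #1\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PSU}{PSU}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}

\begin{document}

\title[The maximal order of automorphism groups]{The maximal order of automorphism groups of function fields over a fixed finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ma and Xing asked how fast the automorphism group of a function field $F$ over a fixed finite field $\F_q$ can grow with the genus $g_F$, and which asymptotic quantity measures this growth. We answer both questions by proving that, for every prime power $q$,
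\[
\limsup_{g_F\to\infty}\frac{|\Aut(F/\F_q)|}{g_F\cdot q^{\frac32\sqrt{\log_q g_F}}}=\frac{2q^{13/8}}{q^2-1}.
\]
The function fields that approach this limit are Galois extensions of members of one explicit family with group $\PGL_n(q)$.

We also show that such growth is confined to rare genera. On average over $g$, the largest automorphism group in genus $g$ has order $O(g)$. The upper bounds use the classification of finite simple groups.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $q=p^f$ is a fixed power of a prime $p$. We write $F/\F_q$ for a function field of one variable with full constant field $\F_q$. Its genus is $g_F$, and $\Aut(F/\F_q)$ is the group of automorphisms of $F$ that fix $\F_q$ elementwise.

The Hurwitz bound $84(g_F-1)$ fails in positive characteristic because of wild ramification. Stichtenoth \cite{St73} replaced it by a bound of order $g_F^4$, and Henn \cite{He78} showed that $|\Aut(F/\F_q)|<8g_F^3$ for $g_F\ge2$, apart from four families. In these families the field of definition of the automorphisms grows with the genus. They say nothing about the situation met in coding theory and cryptography, where $q$ is fixed and the genus tends to infinity.

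That situation was studied by Ma and Xing \cite{MX17}. For the largest order $m_F$ of an abelian subgroup of $\Aut(F/\F_q)$, they proved that $M_q=\limsup (m_F\log_qm_F)/g_F$ lies between $2$ and $4$. It is now known that $M_q=2$ \cite{MXX26}. They also gave tame towers whose groups grow linearly with the genus. For the full group this leaves a gap between linear and cubic growth. Their Open Problem~1 asks for the true behavior of $|\Aut(F/\F_q)|$ for fixed $q$, and for the right asymptotic quantity.

We solve this problem. The right quantity is
\[
L_q=\limsup_{g_F\to\infty}\frac{|\Aut(F/\F_q)|}{g_F\cdot q^{\frac32\sqrt{\log_q g_F}}},
\]
taken over all function fields $F/\F_q$. We prove in Theorem \ref{main} that
\[
L_q=\frac{2q^{13/8}}{q^2-1}.
\]
The same theorem describes the extremal function fields. Put $\qn n=(q^n-1)/(q-1)$. The limit is attained by the Galois closures of $\F_q(y)/\F_q(t)$ with
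\begin{equation}\label{extremal}
t=\frac{y^{\qn n}}{(y+1)^{\qn a}},
\end{equation}
where $n=2a+1$ runs through the large primes. Conversely, over $\overline\F_q$, all but finitely many members of any sequence that attains the limit are Galois extensions of such Galois closures, with $n$ odd and $a=(n\pm1)/2$.

The typical genus behaves differently. Let $\mu_q(g)$ be the maximum of $|\Aut(F/\F_q)|$ over the function fields of genus $g$. Theorem \ref{average} shows that $\mu_q(g)/g$ is bounded on average, and that it is bounded when $g-1$ is not divisible by a fixed prime $\ell\ne p$. For example, if $q$ is odd, then a linear bound holds for all function fields of even genus.

The main new tool is Proposition \ref{key}. Suppose that a Galois cover of the affine line is unramified and is defined over $\F_q$ together with its automorphisms. If its group has an irreducible representation of dimension $n\ge2$ in characteristic $p$, then its wild different at infinity, divided by the ramification index, exceeds $1$ by at least $\frac12q^{-n/2-2}$. This estimate does not depend on the order of the group or on the field generated by the representation. Tame ramification can contribute a further factor of about $q^n$, and together these give the exponent $3/2$.

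Several ingredients come from earlier work. The covers \eqref{extremal} are a form of Abhyankar's trinomial covers \cite{Ab94}, and for $n=3$ they give the Dickson--Guralnick--Zieve curve \cite{GKT19}. The list of ramification types in Lemma \ref{types} is due to Stichtenoth \cite{St73}. The first step in the proof of Proposition \ref{key} adapts the idea of Tango's bound \cite{Ta72}. The use of representations in characteristic different from $p$ to bound the genus follows Guralnick \cite{Gu03}, who treated groups of Lie type of bounded rank as monodromy groups.

Section 2 collects the ramification theory that we need. Section 3 bounds the size of simple automorphism groups. In Section 4 we pass to arbitrary groups, compute $L_q$ and prove the bound on average.

\section{Preliminaries}

Put $k=\overline\F_q$. Unless stated otherwise, the constants implied by $\ll$, $\gg$ and $O(\cdot)$ depend only on $q$. For a function field $K/k$ and a finite group $G\le\Aut(K/k)$, define
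\[
\chi(K,G)=\frac{2g_K-2}{|G|}.
\]
For $G\le\Aut(F/\F_q)$ we put $\chi(F,G)=\chi(Fk,G)$, and ramification always refers to $K=Fk$. If $H$ is a subgroup and $N$ is a normal subgroup of $G$, then
\begin{equation}\label{sub}
\chi(K,H)=[G:H]\,\chi(K,G),\qquad \chi(K^N,G/N)\le\chi(K,G).
\end{equation}
The inequality follows from the Hurwitz genus formula. We will also use that an abelian subgroup of $\Aut(K/k)$ has order at most $4g_K+4$ when $g_K\ge2$ \cite[Theorem 11.79]{HKT08}.

\subsection{Ramification groups}

Our reference is \cite[Chapter IV]{Se79}. Let $z$ be a place of $K^G$, and let $I$ be the inertia group of a place of $K$ above $z$. Then $I=P\rtimes C$, where $P$ is a $p$-group and $C$ is cyclic of order $m$ prime to $p$. Put $e=|I|$. Denote the lower and upper ramification groups by $G_i$ and $G^u$, and define
\[
s=\frac1e\sum_{i\ge1}(|G_i|-1)=\int_0^\infty\Big(1-\frac1{|G^u|}\Big)du .
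\]
We write $I_z,P_z,m_z,e_z,s_z$ when the place has to be named. The Hurwitz genus formula becomes
\begin{equation}\label{hurwitz}
\chi(K,G)=2g_{K^G}-2+\sum_z\Big(1-\frac1{e_z}+s_z\Big).
\end{equation}

For $i\ge1$, the group $C$ acts on $G_i/G_{i+1}\subset k$ through the $i$-th power of a faithful character. Hence
\begin{equation}\label{div}
m\mid i\,(|G_i|-|G_{i+1}|),\qquad\text{and, summing over $i$,}\qquad s|P|\in\Z .
\end{equation}
If $P\ne1$ and $v$ is the largest upper break, then
\begin{equation}\label{sv}
s\ge\frac{|P|-1}{e}\ge\frac1{2m},\qquad \frac v2\le v\Big(1-\frac1{|G^v|}\Big)\le s\le v .
\end{equation}
In terms of the different exponent $d$ we have $s=(d-e+1)/e$. This defines $s(E/E_0)$ for every finite separable extension of complete discretely valued fields with residue field $k$. It vanishes for tame extensions, and transitivity of the different gives
\begin{equation}\label{tower}
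s(E/E_0)=s(E_1/E_0)+\frac{s(E/E_1)}{[E_1:E_0]}\qquad(E_0\subset E_1\subset E).
\end{equation}

Now suppose that $G\le\Aut(F/\F_q)$ and that $z$ lies over a place of $F^G$ of degree $\delta$. A Frobenius element of the decomposition group in $F/F^G$ acts on $I/P$ as the $q^\delta$-th power map. By the Schur--Zassenhaus theorem,
\begin{equation}\label{frob}
\text{every $\sigma\in C$ is conjugate in $G$ to $\sigma^{q^\delta}$.}
\end{equation}

\subsection{Swan conductors}

Let $W$ be a finite-dimensional representation of $G$ over $\overline\F_\ell$, where $\ell\neq p$. Its Swan conductor at $z$ is
\[
\Sw_z(W)=\int_0^\infty\codim W^{G^u}\,du .
\]
This is an integer, it is additive in exact sequences of $I_z$-modules, and it is positive exactly when $P_z$ acts nontrivially \cite[Chapter 1]{Ka88}. If $K^G$ is rational, then the Grothendieck--Ogg--Shafarevich formula \cite{Ra65} and the inequality $\dim H^1\ge0$ give
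\begin{equation}\label{gos}
\sum_z\big(\codim W^{I_z}+\Sw_z(W)\big)\ge2\dim W-\dim W^G-\dim(W^*)^G .
\end{equation}
If $W$ is the permutation module on $G/H$, then the left side of \eqref{gos} is the degree of the different of $K^H/K^G$ \cite[Chapter VI]{Se79}.

\subsection{Groups that exceed the Hurwitz bound}

In this subsection we write $\chi=\chi(K,G)$ and assume that $0<\chi<1/42$.

\begin{lemma}\label{types}
The field $K^G$ is rational, $s_z<2$ for all $z$, and $(K,G)$ has one of two types.
\begin{itemize}
\item[(I)] $K^G=k(t)$, the place $t=\infty$ is wildly ramified, $t=0$ is tamely ramified or unramified, and all other places are unramified. In this case
\begin{equation}\label{eta}
\chi=\frac{\eta}{e_0}-\frac1{e_\infty},\qquad\text{where }\ \eta:=e_0s_\infty-1 .
\end{equation}
\item[(II)] The ramified places are either two wild places, or one wild place and two tame places of index $2$. In this case $\chi\ge s_z/2\ge 1/(4m_z)$ for some wild place $z$.
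\end{itemize}
If $G\le\Aut(F/\F_q)$, then in type {\rm I} we can choose $t\in F^G$, and in type {\rm II} the wild places lie over places of $F^G$ of degree at most $2$.
\end{lemma}

\begin{proof}
In \eqref{hurwitz}, a tame ramified place contributes at least $1/2$ and a wild place at least $1$. So $K^G$ has genus $0$. By Hurwitz's classical argument some place is wild, and every configuration not listed gives $\chi\ge1/6$. In type II we have $\chi=\sum(e_zs_z-1)/e_z$, summed over the wild places. Each $e_zs_z$ is a positive integer, so one of them is at least $2$, and $\chi\ge s_z/2$ for that place. The bound $s_z<2$ follows from the two formulas for $\chi$. For the last assertion, note that $\operatorname{Gal}(k/\F_q)$ preserves the set of wild places and the set of tame ramified places.
\end{proof}

\begin{lemma}\label{smallP}
If $|P_z|\le N$ for all $z$, then $\chi\ge c(N)$ for a constant $c(N)>0$.
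\end{lemma}

\begin{proof}
By \eqref{hurwitz}, \eqref{div} and Lemma \ref{types}, we have $\chi=j/N!-1/n_1-1/n_2-1/n_3$ with positive integers $j,n_1,n_2,n_3$, and $j$ is bounded. Every sequence of such numbers has a subsequence in which $j$ is constant and each $n_i$ is nondecreasing. So a positive sequence cannot tend to $0$.
\end{proof}

The next lemma limits the cancellation between the two terms in \eqref{eta}.

\begin{lemma}\label{cancel}
In type {\rm I} we have $\chi\gg\min\{1,\ \eta/e_0,\ \eta^2\}$.
\end{lemma}

\begin{proof}
We drop the subscript $\infty$ and put $N=|P|$. By Lemma \ref{smallP} we may assume that $N\ge5$. If $\chi\ge1/(10e)$, then $\eta/e_0\le11\chi$. So assume that $\chi<1/(10e)$.

By \eqref{div} and \eqref{eta}, the numbers
\[
a=sN,\qquad w=N\eta=e_0a-N,\qquad \kappa=ee_0\chi=mw-e_0
\]
are positive integers. Put $2g'=\sum_{i\ge2}(|G_i|-1)$, so that $ma=N-1+2g'$. Then
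\[
\kappa a=(w-1)N-2w+2g'w .
\]
Our assumption on $\chi$ says that $\kappa a<(N+w)/10$. If $w\ge2$, this gives $N<2.1w/(w-1.1)<5$, which is false. Hence $w=1$, $\eta=1/N$ and $\kappa a=2g'-2$.

By the Katz--Gabber theorem \cite{Ka86}, there is a Galois extension of $k(t)$ with group $I$ that has the given completion at $\infty$, is tame at $0$, and is unramified elsewhere. The fixed field of $P$ in it is $k(t^{1/m})$, over which only $\infty$ ramifies. So its genus is $g'$, and $g'\ge2$ because $\kappa a>0$. The bound for abelian groups yields $m\le4g'+4\le6\kappa a$. Therefore
\[
\chi=\frac{\kappa a}{mN\cdot e_0a}\ge\frac1{6N(N+1)}\ge\frac{\eta^2}{12}.\qedhere
\]
\end{proof}

\section{Asymptotic behavior of simple groups of automorphisms}

In this section $S$ is a nonabelian finite simple group. Let $n(S)$ be its degree if $S$ is alternating, and the dimension of its natural module if $S$ is classical. When there are several such descriptions, we fix one. Orthogonal groups in characteristic $2$ are taken to have even dimension. For all other $S$, put $n(S)=1$. By the classification, a simple group with bounded $n(S)$ has bounded order or is of Lie type and bounded rank.

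\subsection{A lower bound for covers of the affine line}

\begin{proposition}\label{key}
Let $K/k(x)$ be a finite Galois extension with group $\Gamma$ that is unramified at all finite places. Let $\rho:\Gamma\to\GL_n(k)$ be irreducible with $n\ge2$, and let $r=p^d$ with $d\ge1$. Suppose that $\gamma$ is a field automorphism of $K$ that fixes $x$, preserves $k$, commutes with $\Gamma$, and satisfies $\gamma(c^r)=c$ for all entries $c$ of the matrices $\rho(\sigma)$. Then
\[
s_\infty-1\ge\tfrac12\,r^{-n/2-2}.
\]
\end{proposition}

\begin{proof}
Put $\eta=s_\infty-1$ and $e=e_\infty$. Let $A$ be the integral closure of $k[x]$ in $K$. For $y\in A$, let $\deg y$ be the maximum of $-v_{\mathfrak P}(y)/e$ over the places $\mathfrak P$ above $\infty$. This extends the usual degree on $k[x]$. The degree of a vector is the largest degree of a coordinate.

The derivation $\partial=d/dx$ commutes with $\Gamma$ and $\gamma$, has kernel $K^p$, and satisfies $\partial^p=0$. It preserves $A$, since the finite places are unramified. Above $\infty$ we have $v_{\mathfrak P}(dx)=e\eta-1$ and $v_{\mathfrak P}(dy)\ge v_{\mathfrak P}(y)-1$. Hence
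\begin{equation}\label{deriv}
\deg\partial y\le\deg y+\eta .
\end{equation}

For $i\in\Z$, let $\rho_i$ be obtained by raising the entries of $\rho$ to the power $p^i$, and put
\[
M_i=\{w\in A^n:\ \sigma(w)=\rho_i(\sigma)^{-1}w\ \text{ for all }\sigma\in\Gamma\}.
\]
Define $M_i^*$ in the same way from the contragredient of $\rho$. These spaces are nonzero by Hilbert's Theorem 90, and they are stable under $\partial$. Their nonzero elements have positive degree, because neither representation has an invariant vector. The dot product maps $M_i\times M_i^*$ to $A^\Gamma=k[x]$.

The coordinatewise $p$-th power map $\varphi$ sends $M_i$ to $M_{i+1}$ and multiplies degrees by $p$. The map $\gamma$ sends $M_{i+d}$ bijectively to $M_i$ and preserves degrees. So $\Phi=\gamma\varphi^d$ maps $M_i$ to itself and multiplies degrees by $r$. The same holds for the $M_i^*$.

\smallskip
\emph{Step 1: vectors of small degree.} Choose a nonzero $y\in\bigcup_iM_i$ of least degree $\alpha$, say $y\in M_i$. Let $j\le p-1$ be maximal with $\partial^jy\ne0$. Then $\partial^jy\in\varphi(M_{i-1})$, so \eqref{deriv} gives
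\[
p\alpha\le\deg\partial^jy\le\alpha+j\eta .
\]
It follows that $j\ge1$ and $0<\alpha\le\eta$. Put $u=\partial^{j-1}y$ and $w=\partial u$. Then
\[
u,w\in M_i,\qquad w\ne0,\qquad \partial w=0,\qquad \deg u,\ \deg w\le p\eta .
\]
In the same way we find $u^*$ and $w^*=\partial u^*$ in some $M^*_{i'}$. After applying a power of $\gamma$, we may assume that $b=i-i'$ satisfies $0\le b<d$. Put $w'=\varphi^bw^*\in M_i^*$.

\smallskip
\emph{Step 2: independence.} We claim that $w,\Phi w,\dots,\Phi^{n-1}w$ are linearly independent over $K$. Otherwise they span a proper nonzero subspace $U\subset K^n$ with $\Phi(U)\subset U$. Since $\Phi$ is induced by a field endomorphism, it maps the reduced echelon basis of $U$ to a reduced echelon basis of $U$. So it fixes this basis. An element $c\in K$ fixed by $\Phi$ is constant, because $[K:k(\Phi c)]=r[K:k(c)]$ for nonconstant $c$. Thus $U$ is spanned by a subspace $U_0\subset k^n$. As $U$ is also spanned by elements of $M_i$, the subspace $U_0$ is stable under $\rho_i$. This contradicts irreducibility. The claim holds for $w'$ as well.

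\smallskip
\emph{Step 3: orthogonality.} Put $h=\lfloor n/2\rfloor$, and suppose that $p\eta(1+r^{h+1})<1$. For $0\le l\le h$, the polynomial $u\cdot\Phi^lw'\in k[x]$ has degree less than $1$, so it is constant. Since $\partial\Phi^lw'=0$, differentiation gives
\[
w\cdot\Phi^lw'=0\qquad(0\le l\le h).
\]
For $1\le l\le h$, the vector $y_l=\gamma^l\varphi^{dl-b}w$ lies in $M_{i'}$ and is killed by $\partial$. The polynomial $y_l\cdot u^*$ is again constant, so $y_l\cdot w^*=0$. Applying $\varphi^b$ gives
\[
\Phi^lw\cdot w'=0\qquad(1\le l\le h).
\]
Now apply powers of $\Phi$ to these relations. We find that the $K$-spans of $w,\dots,\Phi^hw$ and of $w',\dots,\Phi^hw'$ are orthogonal. By Step 2 both have dimension $h+1>n/2$, which is impossible. Hence $p\eta(1+r^{h+1})\ge1$, and the result follows from $p\le r$.
\end{proof}

\subsection{Groups of Lie type in characteristic $p$}

Let $\tilde S\le\GL_n(k)$ be a finite perfect irreducible group with center $Z$ and $\tilde S/Z=S$. The group $Z$ consists of scalars of determinant $1$. So $|Z|\le n$ and $p\nmid|Z|$.

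\begin{lemma}\label{etabound}
Let $S\le\Aut(F/\F_q)$ be of type {\rm I}. Then $\eta\ge\frac12r^{-n/2-2}$ for $r=q$, and also for every power $r$ of $p$ with $\tilde S\le\GL_n(r)$.
\end{lemma}

\begin{proof}
Choose $t\in F^S$ as in Lemma \ref{types}, and let $x^{e_0}=t$. As $S$ is perfect, $K=Fk$ and $k(x)$ are linearly disjoint over $k(t)$. So $K(x)/k(x)$ has group $S$. By Abhyankar's lemma it is unramified at the finite places.

Let $\pi$ be the Galois group of the maximal extension $K^{\rm ur}$ of $k(x)$ that is unramified at the finite places. The affine line over $k$ has $H^1(\mathbb A^1,Z)=H^2(\mathbb A^1,Z)=0$. Therefore the surjection $\pi\to S$ lifts uniquely to a homomorphism $\pi\to\tilde S$. The lift is onto because $\tilde S$ is perfect. It defines an extension $\tilde K/k(x)$ with group $\tilde S$. The extensions $\tilde K/K$ and $k(x)/k(t)$ are tame. By \eqref{tower}, the invariant $s$ of $\tilde K/k(x)$ at infinity is $e_0s_\infty=\eta+1$.

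If $\tilde S\le\GL_n(r)$, apply Proposition \ref{key} to $\tilde K$ with $\gamma=1$. For $r=q$, start with the automorphism of $K(x)$ that fixes $F(x)$ and acts on $k$ by $c\mapsto c^{1/q}$. It commutes with $S$. Extend it to an automorphism $\gamma$ of $K^{\rm ur}$. Conjugation by $\gamma$ fixes the homomorphism $\pi\to S$, and hence also its unique lift. So $\gamma$ preserves $\tilde K$ and commutes with $\tilde S$, and Proposition \ref{key} applies again.
\end{proof}

\begin{lemma}\label{order}
Let $r>1$ be a power of $p$, and let $\Lambda$ be the set of eigenvalues of a semisimple matrix in $\GL_n(k)$.
\begin{itemize}
\item[(i)] If $\Lambda$ is stable under $\lambda\mapsto\lambda^r$ or under $\lambda\mapsto\lambda^{-r}$, then the matrix has order at most $3r^n$.
\item[(ii)] If $\Lambda$ is stable under both $\lambda\mapsto\lambda^r$ and $\lambda\mapsto\lambda^{-1}$, then it has order at most $6r^{n/2}$.
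\end{itemize}
\end{lemma}

\begin{proof}
In (i), the eigenvalues in an orbit of length $j$ have order dividing one of $r^j\pm1$. Multiply the distinct numbers that occur, and use $\prod_{j\ge1}(1+2^{-j})<3$. For (ii), apply the same argument to the orbits on the pairs $\{\lambda,\lambda^{-1}\}$ with $\lambda\ne\pm1$. There are at most $n/2$ such pairs.
\end{proof}

For $\sigma\in S$ of order prime to $p$, let $\hat\sigma$ be the $|Z|$-th power of a lift of $\sigma$ to $\tilde S$. This matrix is semisimple and does not depend on the lift. The order of $\sigma$ is at most $n$ times that of $\hat\sigma$. If $\sigma$ is conjugate to $\sigma^j$ in $S$, then $\hat\sigma$ is conjugate to $\hat\sigma^j$.

\begin{proposition}\label{defining}
There is a constant $\theta=\theta(q)$ with $\sqrt2\le\theta<3/2$ and the following property. Put $\theta_S=3/2$ if $S=\PSL_n(q)$, and $\theta_S=\theta$ otherwise. Let $S\le\Aut(F/\F_q)$ be of Lie type in characteristic $p$, let $g_F\ge2$, and put $\chi=\chi(F,S)$. Then $1/\chi\ll q^{3n(S)}$, and
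\[
\log_q(1/\chi)\le(\theta_S+o(1))\sqrt{\log_q|S|}\qquad\text{as }n(S)\to\infty .
\]
\end{proposition}

\begin{proof}
We may assume that $\chi<1/42$. Let $r\le q$ be as in Lemma \ref{etabound}. Lemmas \ref{types}, \ref{cancel} and \ref{etabound} give
\begin{equation}\label{master}
\frac1\chi\ll\max\{e_0r^{n/2},\,r^n\}\ \text{ in type I},\qquad \frac1\chi\le4m_z\ \text{ in type II}.
\end{equation}
By \eqref{frob}, $e_0$ is the order of an element conjugate to its $q$-th power, and $m_z$ is the order of an element conjugate to its $q^2$-th power.

If $S$ has bounded rank, then it has a nontrivial irreducible representation over $k$ of bounded dimension, namely a composition factor of the adjoint module. Take $\tilde S=S$ and $r=q$. Then \eqref{master} and Lemma \ref{order} show that $1/\chi$ is bounded.

It remains to treat classical groups with $n=n(S)$ large. Let $Q=q^\tau$ be the field parameter of $S$, so that $\tau\in\frac1f\Z$. We use the natural module. Then $\tilde S\le\GL_n(Q)$, except that $\tilde S\le\GL_n(Q^2)$ for $\PSU_n(Q)$. The eigenvalues of an element of $\tilde S$ are stable under $\lambda\mapsto\lambda^{-Q}$ in the unitary case, and under $\lambda\mapsto\lambda^Q$ in the other cases. In the symplectic and orthogonal cases they are also stable under inversion. Lemma \ref{order} and the order formulas now give
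\[
r=q^{a_1},\qquad e_0\ll nq^{a_2n},\qquad m_z\ll nq^{a_3n},\qquad \log_q|S|=(1+O(1/n))\,a_4n^2,
\]
with the following values.
\[
\begin{array}{l|cccc}
S&a_1&a_2&a_3&a_4\\ \hline
\PSL_n(Q)&\min(1,\tau)&\min(1,\tau)&\min(2,\tau)&\tau\\
\PSU_n(Q),\ Q\ne q&\min(1,2\tau)&\min(1,\tau)&\min(2,\tau)&\tau\\
\PSU_n(q)&1&1/2&1&1\\
\text{symplectic, orthogonal}&\min(1,\tau)&\frac12\min(1,\tau)&\frac12\min(2,\tau)&\tau/2
\end{array}
\]
For $a_2$ in the third row, note that a finite set stable under $\lambda\mapsto\lambda^q$ and $\lambda\mapsto\lambda^{-q}$ is stable under inversion.

By \eqref{master}, we have $1/\chi\ll nq^{an}$ with $a=\max\{a_1/2+a_2,\,a_1,\,a_3\}\le2$. This proves the first bound. The quotients $a_1/\sqrt{a_4}$ and $a_3/\sqrt{a_4}$ never exceed $\sqrt2$. The same is true of $(a_1/2+a_2)/\sqrt{a_4}$ in the last two rows. In the first two rows this last quotient is strictly increasing for $\tau<1$ and strictly decreasing for $\tau>1$, with limit $3/2$ at $\tau=1$. Since $|\tau-1|\ge1/f$ when $Q\ne q$, the second bound follows.
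\end{proof}

\subsection{The other simple groups}

\begin{proposition}\label{cross}
Let $S\le\Aut(K/k)$ with $g_K\ge2$, and suppose that $S$ is not of Lie type in characteristic $p$. Then $1/\chi(K,S)\ll n(S)^{16}$.
\end{proposition}

\begin{proof}
We may assume that $\chi=\chi(K,S)<1/42$. Put $n=n(S)$.

\smallskip
\emph{Large $n$.} If $S$ is classical in characteristic $\ell$, let $V$ be the natural module over $\overline\F_\ell$ of the corresponding quasisimple group $\tilde S$. If $S$ is alternating, let $\tilde S=S$ and let $V$ be the permutation module over $\overline\F_\ell$, for any prime $\ell\ne p$. Then $Y=\End(V)$ and $W=Y^{\otimes4}$ are self-dual $S$-modules. Put $D=\dim W=n^8$. We need three facts.

(a) \emph{$\dim W^S$ is bounded.} The group $\tilde S$ contains an alternating group $A_h$ with $h\ge n/2-1$, which permutes basis vectors or hyperbolic pairs. So $V$ has a basis consisting of at most two natural $A_h$-orbits and at most two fixed vectors. Then $\dim W^{A_h}$ is the number of orbits on $8$-tuples of basis vectors, and this number is bounded.

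(b) \emph{If $H\le S$ is cyclic or a $p$-group, then $\dim W^H\ge D/|H|$.} The Brauer character of $W$ is nonnegative, which settles the case $\ell\nmid|H|$. For cyclic $H$, first take invariants under the part of order prime to $\ell$. Then use that an element of order $\ell^j$ has Jordan blocks of size at most $\ell^j$.

(c) \emph{$\dim W^I\to\infty$ as $n\to\infty$, uniformly over the inertia groups $I=P\rtimes C$.} The space $T=(Y\otimes Y)^P$ is a self-dual module for the cyclic group $C$. Hence
\[
\dim W^I\ge\dim\End_C(T)\ge\dim T=\dim\End_P(Y).
\]
The last number is at least the length of the semisimple $P$-module $Y$. Lift $P$ to a $p$-subgroup of $\tilde S$. Suppose that $V$ splits under it into $b$ irreducible summands, and that the largest one, $V_1$, has dimension $p^j$. Then $n\le bp^j$, and $Y$ has length at least $b$. The constituents of $\End(V_1)$ have $p$-power dimensions that add up to $p^{2j}$, and one of them is trivial. Since $p^{2j}-1$ is not a sum of fewer than $2j$ powers of $p$, the length of $Y$ is also at least $2j$. This proves (c).

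By (b), we have $\Sw_z(W)\le Ds_z$ for all $z$. For large $n$ the module $W$ is nontrivial by (a), and therefore faithful. So $s_z\ge1/D$ at every wild place, and $\chi\ge1/(2D)$ in type II. In type I, inequality \eqref{gos} and (a)--(c) give
\[
Ds_\infty-D/e_0\ge\dim W^{I_\infty}-2\dim W^S\ge1
\]
for large $n$. Thus $\eta\ge\eta/e_0\ge1/D$, and $\chi\gg D^{-2}$ by Lemma \ref{cancel}.

\smallskip
\emph{Bounded $n$.} Now $S$ has a faithful representation of bounded dimension in characteristic different from $p$. By Lemma \ref{smallP}, it suffices to bound $|P|$ for every inertia group $I=P\rtimes C$. The representation is monomial on $P$. So $P$ has an abelian normal subgroup $A$ of bounded index with a bounded number of generators. Let $C_0$ be the centralizer of $P$ in $C$. The group $C/C_0$ acts faithfully on the Frattini quotient of $P$, so its order is bounded.

Let $E/E_0$ be the local extension with group $I$, and put $E_1=E^{AC_0}$ and $E_2=E^{C_0}$. The degree $[E_1:E_0]$ is bounded and $s(E/E_0)<2$. By \eqref{tower} and \eqref{sv}, the largest upper break of the abelian extension $E_2/E_1$ is bounded. Its group is $A$. By Schmid's conductor formula \cite{Sc37}, a totally ramified cyclic extension of degree $p^j$ in characteristic $p$ has an upper break at least $p^{j-1}$. So the exponent of $A$ is bounded, and hence so is $|P|$.
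\end{proof}

An alternating or classical group satisfies $\log|S|\gg n(S)$. Propositions \ref{defining} and \ref{cross} therefore combine as follows.

\begin{theorem}\label{simple}
Let $S\le\Aut(F/\F_q)$ be a nonabelian simple group, with $g_F\ge2$. Then $1/\chi(F,S)\ll q^{3n(S)}$, and
\[
\log_q\frac1{\chi(F,S)}\le(\theta_S+o(1))\sqrt{\log_q|S|}\qquad\text{as }n(S)\to\infty .
\]
Here $\theta_S=3/2$ for $S=\PSL_n(q)$, and $\theta_S=\theta(q)<3/2$ for all other $S$.
\end{theorem}

\section{Asymptotic behavior of the full automorphism group}

\subsection{Reduction to simple groups}

Up to isomorphism there are finitely many function fields of genus $0$ or $1$ over $\F_q$, and their automorphism groups are finite. Let $B=B(q)$ bound the orders of these groups.

\begin{lemma}\label{reduce}
Let $G\le\Aut(F/\F_q)$ with $g_F\ge2$. Let $N_0$ be maximal among the normal subgroups of $G$ whose fixed field has genus at least $2$. Put $F'=F^{N_0}$ and $\bar G=G/N_0$. If $\chi(F,G)$ is small enough in terms of $q$, then the following hold.
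\begin{itemize}
\item[(i)] $\bar G$ has a unique minimal normal subgroup $N$. Its index is at most $B$, and $N\cong S^j$ with $S$ nonabelian simple.
\item[(ii)] $S$ acts faithfully on a function field $F''/\F_q$ of genus at least $2$, with
\[
\chi(F'',S)\le B\chi(F',\bar G)\le B\chi(F,G).
\]
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{sub} we have $2/|\bar G|\le\chi(F',\bar G)\le\chi(F,G)$, so $|\bar G|$ is large. Every nontrivial normal subgroup of $\bar G$ has a fixed field of genus at most $1$, and hence has index at most $B$. Two distinct minimal normal subgroups would force $|\bar G|\le B^2$. So there is only one, say $N$, and $\chi(F',N)\le B\chi(F',\bar G)$.

If $N$ were abelian, then $|N|\le4g_{F'}+4$ and $\chi(F',N)\ge1/6$, which is excluded. So $N\cong S^j$ with $S$ nonabelian simple. The group $\bar G/N$ permutes the factors transitively, so $j\le B$. As $|\bar G|$ is large, it follows that $|S|>B$. Let $F''$ be the subfield of $F'$ fixed by $j-1$ of the factors. Then $S$ acts faithfully on $F''$, so $g_{F''}\ge2$. Finally, $\chi(F'',S)\le\chi(F',N)$ by \eqref{sub}.
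\end{proof}

\subsection{Groups with socle $\PSL_n(q)$}

Put
\[
\chi_n=(q^2-1)\,q^{-(3n+1)/2}.
\]
For positive integers $a,b$ with $a+b=n$, we will use the identity
\begin{equation}\label{identity}
\frac{\qn n}{\qn n-\qn a-\qn b}=1+\frac1{q^a-1}+\frac1{q^b-1}.
\end{equation}

\begin{proposition}\label{sharp}
Consider a sequence of groups $G\le\Aut(F/\F_q)$ with $g_F\ge2$ and $S=\PSL_n(q)\le G\le\Aut(S)$, where $n\to\infty$. Then
\[
\chi(F,G)\ge(1-o(1))\,\chi_n .
\]
Suppose that $\chi(F,G)/\chi_n\to1$. Then, for all large terms, $n$ is odd, $G=\PGL_n(q)$, and $Fk$ is the Galois closure of the extension $k(y)/k(t)$ given by \eqref{extremal} with $a=(n\pm1)/2$.
\end{proposition}

\begin{proof}
Put $K=Fk$ and $\chi=\chi(K,G)$. We may assume that $\chi\le2\chi_n$ and that $n$ is large.

\smallskip
\emph{Step 1: $G\le\PGL_n(q)$.} The index $[G:S]$ is at most $2f(q-1)$, so $\chi(K,S)\ll q^{-3n/2}$. We use \eqref{master} with $r=q$. Type II would give $1/\chi(K,S)\ll nq^n$. So $(K,S)$ has type I, and its index $e_0$ is $\gg q^n$.

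The group $G/S$ acts faithfully on $K^S=k(t)$ and fixes the places $0$ and $\infty$. So it multiplies $t$ by roots of unity. Hence $(K,G)$ also has type I, its inertia group $I_0$ is cyclic, and $G=SI_0$. Let $\sigma$ generate $I_0\cap S$.

Suppose that a generator of $I_0$ is not in $\PGL_n(q)$. Modulo $\PGL_n(q)$ it is then a nontrivial field, graph or graph-field automorphism. It lifts to an automorphism of $\operatorname{SL}_n(q)$ that fixes $\hat\sigma$. So the eigenvalues of $\hat\sigma$ are stable under inversion, or under a map $\lambda\mapsto\lambda^{\pm p^i}$ with $0<i<f$. By Lemma \ref{order}, the order of $\sigma$ is $o(q^n)$. This is a contradiction.

\smallskip
\emph{Step 2: the inertia groups.} From now on all invariants refer to $(K,G)$, we write $K^G=k(t)$, and we drop the subscript $\infty$. We have $e_0\gg q^n$. Lemma \ref{smallP} gives $|P|\ge3$, so $es\ge2$ and
\[
s/2\le s-1/e=\chi+1/e_0\ll q^{-n}.
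\]
By \eqref{div} and \eqref{sv}, it follows that
\begin{equation}\label{sizes}
v\ll q^{-n},\qquad |P|\gg q^n,\qquad m\gg q^n,\qquad e\gg q^{2n}.
\end{equation}

Let $V=\F_q^n$, let $\Omega=\mathbb P(V)$, and let $H\le G$ be the stabilizer of a point of $\Omega$. Then $\chi(K,H)=\qn n\chi\to0$, so Lemma \ref{types} applies to $(K,H)$. In particular $K^H$ is rational. The places of $K^H$ above $\infty$ correspond to the orbits of $I$ on $\Omega$. Each has ramification index at least $e/\qn n>2$ in $K$. By Lemma \ref{types} there are at most two such places. If there are two, then no other place of $K^H$ ramifies in $K$.

The group $P$ lifts uniquely to a $p$-subgroup of $\GL(V)$. Let $U$ be its fixed space, and put $a=\dim U$ and $b=n-a$. Then $a,b>0$, and $I$ preserves $U$. So $I$ has exactly two orbits, namely $\mathbb P(U)$ and its complement. Consequently $I_0$ acts freely on $\Omega$, and
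\[
e_0\mid\qn n .
\]
Since $I$ is transitive on $\mathbb P(V/U)$ and $(V/U)^P\ne0$, the group $P$ acts trivially on $V/U$. So $P$ embeds in $\operatorname{Hom}(V/U,U)$ and is abelian. A lift of a generator of $C$ is semisimple and acts irreducibly on $U$ and on $V/U$. Hence $m$ divides $\operatorname{lcm}(q^a-1,q^b-1)$. By \eqref{sizes}, this forces $a\ne b$.

\smallskip
\emph{Step 3: the largest break.} Let $W$ be the permutation module on $\Omega$. The Hurwitz genus formula for the extension $K^H/K^G$ of rational fields reads
\[
2\qn n-2=\big(\qn n-\qn n/e_0\big)+\big(\qn n-2+\Sw_\infty(W)\big).
\]
So $\Sw_\infty(W)=\qn n/e_0$. The group $P$ has at least $\qn a+\qn b$ orbits on $\Omega$, whence $\Sw_\infty(W)\le v(\qn n-\qn a-\qn b)$. By \eqref{identity},
\begin{equation}\label{ev}
e_0v\ge1+q^{-a}+q^{-b}.
\end{equation}

Let $i$ be the largest lower break. Then $G^v=G_i$ and $v=s+i/e$. By \eqref{div}, the denominator of $v(|G^v|-1)$ divides $|P|$. The Hasse--Arf theorem for the abelian group $P$ gives $mv\in\Z$. Therefore $v(|G^v|-1)$ is a positive integer. Thus $1/|G^v|\le v$, and $s\ge v(1-v)$ by \eqref{sv}.

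Together with \eqref{sizes} and \eqref{ev}, this yields $\eta\ge q^{-a}+q^{-b}-O(q^{-n})$. Put $\delta=|a-b|\ge1$. Since $e_0\le\qn n$ and $1/e\ll q^{-2n}$, formula \eqref{eta} gives
\[
\chi\ge(1-o(1))\frac{q^{-a}+q^{-b}}{e_0}
=(1-o(1))\cdot\frac{\qn n}{e_0}\cdot\frac{q^{\delta/2}+q^{-\delta/2}}{q^{1/2}+q^{-1/2}}\cdot\chi_n .
\]
This proves the inequality.

If $\chi/\chi_n\to1$, then eventually $\delta=1$ and $e_0=\qn n$. So $n$ is odd. The group $I_0$ is the image of a Singer cycle, whose determinant generates $\F_q^*$, and hence $G=\PGL_n(q)$. On the rational field $K^H$, the function $t$ has a single zero and two poles, of orders $\qn a$ and $\qn n-\qn a$. Put these three places at $y=0,-1,\infty$. After scaling $t$ we obtain \eqref{extremal}.
\end{proof}

\subsection{The value of $L_q$}

The next example shows that Proposition \ref{sharp} is best possible.

\begin{example}\label{ex}
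Let $n>q$ be a prime, and put $a=(n-1)/2$ and $b=a+1$. The numbers $\qn n$ and $\qn n-\qn a=q^a\qn b$ are coprime. Choose integers $i,j$ with $i\qn n-jq^a\qn b=1$, and let $F_n$ be the splitting field over $\F_q(t)$ of
\[
X^{\qn n}+t^iX^{\qn a}+t^j .
\]
The roots are the $(q-1)$-th powers of the nonzero roots of the separable additive polynomial $X^{q^n}+t^iX^{q^a}+t^jX$. They therefore correspond to the points of $\mathbb P^{n-1}(\F_q)$, and the Galois group is contained in $\PGL_n(q)$.

For a root $\xi$, put $y=t^{i-j}\xi^{\qn a}$. Then $y+1=-t^{-j}\xi^{\qn n}$, and so
\[
y^{\qn n}/(y+1)^{\qn a}=\pm t .
\]
Comparing degrees gives $\F_q(t,\xi)=\F_q(y)$. So $F_n$ is the Galois closure of \eqref{extremal}, up to the sign of $t$. Since $dt/t=dy/(y(y+1))$, only $t=0$ and $t=\infty$ ramify. The ramification index in $\F_q(y)$ is $\qn n$ above $0$. The indices above $\infty$ are $\qn a$ and $q^a\qn b$.

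It follows that the preimage of $\operatorname{Gal}(F_nk/k(t))$ in $\GL_n(q)$ contains a Singer cycle and has order divisible by $p$. By Kantor's theorem \cite{Kn80}, a subgroup of $\GL_n(q)$ that contains a Singer cycle has a naturally embedded normal subgroup $\GL_{n/d}(q^d)$ for some $d\mid n$. If $d=n$, then its order divides $n(q^n-1)$, which is prime to $p$. So $d=1$. The Galois group is therefore $G=\PGL_n(q)$ over both $k(t)$ and $\F_q(t)$. Hence $\F_q$ is the full constant field of $F_n$, and $G\le\Aut(F_n/\F_q)$. As $|G|\to\infty$, also $g_{F_n}\to\infty$.

We have $e_0=\qn n$. As in Step 3 above, the permutation module $W$ has $\Sw_\infty(W)=1$. The normal Sylow subgroup $P$ of $I_\infty$ has $\qn a$ orbits of length $1$ and $\qn b$ orbits of length $q^a$. Every composition factor of the $I_\infty$-module $W/W^P$ has positive Swan conductor, so this module is irreducible. The normal subgroup $G^v$ acts nontrivially on it, and thus has no nonzero fixed vector. Hence $v(\qn n-\qn a-\qn b)=1$. By \eqref{hurwitz}, \eqref{sv} and \eqref{identity},
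\[
\chi(F_n,G)\le v-\frac1{\qn n}=\frac1{\qn n}\Big(\frac1{q^a-1}+\frac1{q^b-1}\Big)=(1+o(1))\,\chi_n .
\]
\end{example}

\begin{theorem}\label{main}
For every prime power $q$,
\[
L_q=\limsup_{g_F\to\infty}\frac{|\Aut(F/\F_q)|}{g_F\cdot q^{\frac32\sqrt{\log_q g_F}}}=\frac{2q^{13/8}}{q^2-1}.
\]
Suppose that the quotient tends to $L_q$ along a sequence with $g_F\to\infty$. Then, for all but finitely many of its members, $\Aut(F/\F_q)$ has a normal subgroup $N_0$ with quotient $\PGL_n(q)$, where $n$ is odd, such that $F^{N_0}k$ is the Galois closure of the extension $k(y)/k(t)$ given by \eqref{extremal} with $a=(n\pm1)/2$.
\end{theorem}

\begin{proof}
Write $R(F)$ for the quotient in the statement, and put $L=2q^{13/8}/(q^2-1)$. We will use
\begin{equation}\label{const}
\frac2{\chi_n}=L\,q^{\frac32(n-\frac34)},\qquad \sqrt{n^2-\tfrac32n+O(1)}=n-\tfrac34+o(1).
\end{equation}

For the fields of Example \ref{ex} we have $g_{F_n}=1+|G|\chi(F_n,G)/2$. Therefore $\log_qg_{F_n}\le n^2-\frac32n+O(1)$ and $|G|/g_{F_n}\ge(1-o(1))\,2/\chi_n$. By \eqref{const}, $R(F_n)\ge L-o(1)$. So $L_q\ge L$.

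For the converse, take a sequence with $g=g_F\to\infty$ and $R(F)\ge L/2$. Put $G=\Aut(F/\F_q)$. Then $\chi(F,G)<2g/|G|\to0$, so Lemma \ref{reduce} applies. We use its notation and put $\chi'=\chi(F',\bar G)$. Then
\begin{equation}\label{two}
\frac{|G|}g<\frac2{\chi'}\le\frac{2B}{\chi(F'',S)},\qquad g\ge g_{F'}>\frac{|S|\chi'}2 .
\end{equation}
By Theorem \ref{simple} we have $n(S)\to\infty$. Since $|S|^j\le|G|$, the same theorem gives
\[
\tfrac32\sqrt{\log_qg}-O(1)\le\log_q\frac{|G|}g\le\Big(\frac{\theta_S}{\sqrt j}+o(1)\Big)\sqrt{\log_q|G|}.
\]
These inequalities imply that $\log|G|\sim\log g$, and then that $\theta_S/\sqrt j\ge3/2-o(1)$. So eventually $j=1$ and $S=\PSL_n(q)$. As $S$ is the only minimal normal subgroup of $\bar G$, its centralizer is trivial and $\bar G\le\Aut(S)$.

Proposition \ref{sharp} now gives $\chi'\ge(1-o(1))\chi_n$. Since $|S|\gg q^{n^2}$, it follows from \eqref{two} that $\log_qg\ge n^2-\frac32n-O(1)$. By \eqref{const} and \eqref{two},
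\[
R(F)\le(1+o(1))\,\frac{\chi_n}{\chi'}\,L\le L+o(1).
\]
Hence $L_q=L$. If $R(F)\to L$, then $\chi'/\chi_n\to1$, and the last assertion follows from Proposition \ref{sharp}.
\end{proof}

\subsection{A linear bound for most genera}

Recall that $\mu_q(g)$ is the largest order of $\Aut(F/\F_q)$ with $g_F=g$.

\begin{theorem}\label{average}
For every prime $\ell\ne p$ there is a constant $c(q,\ell)$ such that $\mu_q(g)\le c(q,\ell)\,g$ for all $g\ge2$ with $\ell\nmid g-1$. Moreover,
\[
\frac1X\sum_{2\le g\le X}\frac{\mu_q(g)}g\ll1 .
\]
\end{theorem}

\begin{proof}
Suppose that $G=\Aut(F/\F_q)$ satisfies $|G|\ge2^ig$, where $g=g_F\ge2$ and $i\ge i_0(q)$ is large. By Lemma \ref{reduce} and Theorem \ref{simple}, $G$ has a composition factor $S$ with $q^{3n(S)}\gg2^i$. As in the proof of Proposition \ref{cross}, $S$ contains an alternating group of degree at least $n(S)/2-1$. So $A_h$ is a subquotient of $G$ for $h=\lfloor ci\rfloor$, with a constant $c=c(q)>0$.

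Let $\ell\ne p$ be a prime with $\ell\le h/2$, and let $H$ be a Sylow $\ell$-subgroup of $G$. Then $H$ has an elementary abelian subquotient of rank $\lfloor h/\ell\rfloor-1$. So the index of every cyclic subgroup of $H$ is divisible by $\ell^{\lfloor h/\ell\rfloor-2}$. The extension $F/F^H$ is tame, with cyclic inertia groups. Every term of its Hurwitz genus formula is therefore divisible by this power of $\ell$. Hence
\[
D_i:=\prod_{\ell\ne p,\ \ell\le h/2}\ell^{\lfloor h/\ell\rfloor-2}\quad\text{divides}\quad 2g-2 .
\]
If $\ell\nmid g-1$, this bounds $i$ in terms of $q$ and $\ell$, which proves the first assertion.

The series $\sum_\ell(\log\ell)/\ell$ diverges, so $(\log D_i)/i\to\infty$. At most $2X/D_i$ integers $g\in[2,X]$ satisfy $D_i\mid2g-2$. Therefore
\[
\sum_{2\le g\le X}\frac{\mu_q(g)}g\le2^{i_0}X+\sum_{i\ge i_0}2^{i+1}\cdot\frac{2X}{D_i}\ll X.\qedhere
\]
\end{proof}

\end{document}
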